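\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\divi}{div}

\title[Large index and Fano fibrations without sections]{Fano varieties of large index\\ and Fano fibrations without sections}
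\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$. In every dimension $n\ge 3p-2$ we construct a smooth Fano variety of coindex $3p-2$ that violates Kodaira vanishing in degree one. This coindex is optimal up to a constant factor. From the same construction we deduce that the $C_1$ conjecture is false for Fano varieties with geometrically terminal singularities, in every positive characteristic. Over $k((\tau))$, and over the function field of any curve, there is a regular Fano variety that is geometrically terminal and has no rational point. It comes from a Mori fibre space over $\PP^1$ with smooth total space and no section.
\end{abstract}

\maketitle

\section{Introduction}

The minimal model program seeks to turn a uniruled variety into a Mori fibre space, whose generic fibre is a Fano variety with terminal singularities. Two properties of such varieties are used constantly in characteristic zero. They satisfy Kodaira vanishing, and over the function field of a complex curve they have rational points. The first property underlies the classification of Fano manifolds of large index \cite{KO73,Fuj90,Muk89}. The second follows from their rational connectedness \cite{Zha06,HM07} and the theorem of Graber--Harris--Starr \cite{GHS03}. It implies that every complex Mori fibre space over a curve has a section. It is also a case of the \emph{$C_1$ conjecture} of Lang and Manin, which predicts that Fano varieties over $C_1$ fields have rational points.

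In characteristic $p>0$, there is considerable evidence for the second property. De Jong--Starr \cite{dJS03} proved it for separably rationally connected varieties over function fields of curves, and Esnault \cite{Esn03} proved the $C_1$ conjecture for smooth Fano varieties over finite fields. The minimal model program requires a form of the conjecture that allows mild singularities. In this direction, Gongyo--Nakamura--Tanaka \cite{GNT19} found rational points on log Fano threefolds over finite fields of characteristic $p>5$. Bernasconi--Tanaka \cite{BT22} found rational points on surfaces of del Pezzo type over $C_1$ fields of characteristic $p\ge7$, and points over purely inseparable extensions for smaller $p$. To our knowledge, it was open whether a geometrically terminal Fano variety over a $C_1$ field must have a rational point.

The first property is known to fail. Smooth Fano varieties violating Kodaira vanishing were found by Haboush--Lauritzen \cite{HL93} for $p=2$ and by Totaro \cite{Tot19} for all $p$. Schr\"oer \cite{Sch07} and Maddock \cite{Mad16} constructed del Pezzo surfaces with $H^1(\cO)\ne0$ over imperfect fields. Recently, Waldron--Witaszek \cite{WW26} used a quotient by a foliation to construct a smooth Fano fourfold in characteristic $2$ with $H^1(\cO)\neq0$. Their fourfold is not separably rationally connected.
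\medskip

We show here that Kodaira vanishing still fails when the index is within a bounded distance of the dimension. A large index leaves room to impose further conditions, and we use this room to produce terminal Fano varieties without rational points. From now on, $k$ is an algebraically closed field of characteristic $p>0$. If $X$ is a Fano variety of dimension $n$ and $-K_X\equiv\iota L$ for an ample line bundle $L$, we call $n+1-\iota$ the \emph{coindex} of $(X,L)$.

\begin{thmintro}\label{thm:A}
\leavevmode
\begin{enumerate}
\item For every $n\ge3p-2$, there are a smooth Fano variety $X$ over $k$ of dimension $n$ and Picard number one, and an ample line bundle $L$ on $X$, such that
\[
-K_X\equiv(n+3-3p)L\qquad\text{and}\qquad H^1(X,L^{-1})\ne0 .
\]
\item If $X$ is a smooth Fano variety over $k$ of dimension at least $2$ and $(X,L)$ has coindex less than $p-1$, then $H^1(X,L^{-1})=0$.
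\end{enumerate}
\end{thmintro}

In large dimension, the least coindex at which this vanishing fails therefore lies between $p-1$ and $3p-2$. Part (ii) is included for comparison. It is the argument of Ekedahl and Koll\'ar \cite[II.6]{Kol96}, combined with the sharp bend-and-break theorem of Jovinelly--Lehmann--Riedl \cite{JLR25}.
\medskip

The main application of the construction answers the question on rational points in the negative.

\begin{thmintro}\label{thm:B}
Let $K$ be $k((\tau))$ or the function field of a curve over $k$. Let $q>1$ be a power of $p$, let $r\ge q+2$, and let $n\ge rq(4r+5)$. There is a regular, geometrically integral, projective $K$-variety $Y_K$ of dimension $n$ such that:
\begin{enumerate}
\item $Y_K\times_K\bar K$ is a Gorenstein terminal Fano variety of Picard number one, with hypersurface singularities, and its singular locus has codimension $r$;
\item the greatest common divisor of the degrees of the closed points of $Y_K$ is $q$. In particular, $Y_K(K)=\varnothing$.
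\end{enumerate}
\end{thmintro}

These fields are $C_1$ by the theorems of Tsen and Lang. Since $r$ is arbitrary, no fixed lower bound on the codimension of the non-smooth locus repairs the conjecture. Since $q$ is arbitrary, neither does passing to an extension of $K$ whose degree is bounded in terms of $p$. The varieties $Y_K$ are not smooth over $K$. We do not settle the $C_1$ conjecture for \emph{smooth} Fano varieties, nor Koll\'ar's version for separably rationally connected varieties; see Remark~\ref{rmk:smooth}.

Theorem~\ref{thm:B} is obtained from the generic fibre of the following fibration.

\begin{thmintro}\label{thm:C}
For $q,r,n$ as in Theorem~\ref{thm:B}, there are a smooth Fano variety $\cY$ over $k$ of dimension $n+1$ and Picard number two, and a Mori fibre space $\theta\colon\cY\to\PP^1$, such that:
\begin{enumerate}
\item the closed fibres over $\Aff^1$ are all isomorphic to one Gorenstein terminal Fano variety $Y$, on which $\alpha_q$ acts freely;
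\item the fibre over $\infty$ is a smooth Fano variety taken with multiplicity $q$.
\end{enumerate}
In particular, $\theta$ has no section.
\end{thmintro}

We outline the proofs. In \S\ref{sec:quotient} we let $\alpha_q^r$ act on a polynomial ring by translating the \emph{inverses} of the variables. The projective spectrum of the invariant ring is smooth outside a locus whose dimension is bounded independently of the number of variables. A bounded number of hypersurfaces of bounded degree thus cut out a smooth variety $X$ of bounded coindex. This gives Theorem~\ref{thm:A} in \S\ref{sec:index}. In general $X$ carries $r$ classes in $H^1(X,L^{-1})$. We multiply them by $r$ sections of $L$ and add the results, which gives an $\alpha_q$-torsor $Y\to X$ with local equation
\[
w^q=t_1^qz_1+\dots+t_r^qz_r .
\]
For $r=1$ such a torsor is not normal. The main point, proved in \S\ref{sec:terminal}, is that it is terminal for $r\ge q+2$. In \S\ref{sec:fibration} we twist $Y$ by a ramified $\alpha_q$-torsor over $K$.

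Several ingredients are classical. Cutting a quotient so as to miss its singularities is the method of Godeaux--Serre \cite{Ser58}. Quotients of projective space by non-linear vector fields appear in \cite{Hir99,Mad16}. Our treatment of the critical points of an inseparable cover follows Koll\'ar \cite{Kol95}. The passage from a torsor to a multiple fibre is familiar from elliptic surfaces \cite{KU85}. It can be applied to any Fano variety with a nontrivial $\alpha_p$-torsor, such as the fourfold of \cite{WW26}, but by itself it does not ensure that the general fibre is even normal.

\begin{conventions}
A \emph{variety} is an integral separated scheme of finite type over a field, which is $k$ unless another field is named. A \emph{Fano variety} is a normal projective variety with ample anticanonical divisor. Numerical equivalence is denoted $\equiv$. For a divisorial valuation $v$ over a normal Gorenstein variety $Y$, we write $a_Y(v)$ for its log discrepancy. Thus $Y$ is \emph{terminal} if $a_Y(v)>1$ for all exceptional $v$. Resolution of singularities is not used.
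\end{conventions}

\section{Preliminaries}

\subsection{Hypersurfaces with a nodal plane section}
Let $(A,\fm)$ be the local ring of a closed point of a smooth variety. Let $\Phi,h\in A$, with $A/(\Phi)$ a normal domain and $h\notin(\Phi)$. Suppose that
\begin{equation}\label{eq:fedder}
(\Phi h)^{p-1}\notin\fm^{[p]} .
\end{equation}
Then the pair $(\Spec A/(\Phi),\divi h)$ is $F$-pure by Fedder's criterion \cite{Fed83,HW02}, and hence log canonical by \cite[Thm.~3.3]{HW02}.

\begin{lemma}\label{lem:node}
Let $x_1,\dots,x_l$ be a regular system of parameters of $A$, with $l\ge4$. Assume that $Y=\Spec A/(\Phi)$ is normal and that
\[
\Phi(x_1,x_2,0,\dots,0)\equiv x_1x_2\pmod{(x_1,x_2)^3}.
\]
Then $a_Y(v)\ge0$ for every divisorial valuation $v$ over $Y$, and $a_Y(v)\ge2$ if $v$ is centred at the closed point.
\end{lemma}

\begin{proof}
The monomial $(x_1x_2)^{p-1}$ has coefficient $1$ in the power series $\Phi^{p-1}$. So \eqref{eq:fedder} holds for $h=x_3x_4$, and therefore $a_Y(v)\ge v(x_3)+v(x_4)$.
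\end{proof}

We will use the following fact to verify the hypothesis. \emph{A quadratic form over $k$ that is not the square of a linear form restricts to $x_1x_2$ on a suitable plane, in suitable coordinates.} Indeed, for $p$ odd the form has rank at least $2$. For $p=2$ its polar form is nonzero, and we take a plane on which the polar form is nondegenerate.

\subsection{Critical points on general complete intersections}
A space $\Gamma$ of sections of a line bundle $M$ \emph{generates $j$-jets} if $\Gamma\to M/\fm_x^{j+1}M$ is surjective for every closed point $x$. If a function $\varphi$ on a smooth variety has a critical point at $x$, its \emph{quadratic part} at $x$ is the class of $\varphi-\varphi(x)$ in $\fm_x^2/\fm_x^3$.

\begin{lemma}\label{lem:bertini}
Let $V$ be a smooth $k$-scheme of finite type and pure dimension $m+c$. Let $\Gamma$ be a finite-dimensional space of sections of a line bundle on $V$, and let $X$ be the zero scheme of a general $(g_1,\dots,g_c)\in\Gamma^c$.
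\begin{enumerate}
\item If $\Gamma$ generates $1$-jets, then $X$ is smooth of pure dimension $m$, or empty.
\item Assume that $\Gamma$ generates $2$-jets. Let $\varphi$ be a regular function on $\Aff^e\times V$, where $e<\binom m2$, such that $\varphi_a=\varphi(a,-)$ has no critical point on $V$ for any $a\in k^e$. Then the set of pairs $(a,x)\in\Aff^e\times X$ such that $x$ is a critical point of $\varphi_a|_X$ has dimension at most $e$. For each such pair, the quadratic part of $\varphi_a|_X$ at $x$ is not a square.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x\in V$ and trivialize the line bundle near $x$. The condition $g_1(x)=\dots=g_c(x)=0$ has codimension $c$ in $\Gamma^c$. Linear dependence of the $dg_i(x)$ is a further condition of codimension $m+1$. Since $\dim V=m+c$, this proves (i).

For (ii), fix $(a,x)$. By (i), we need only consider tuples that vanish at $x$ and have independent differentials there. The point $x$ is critical for $\varphi_a|_X$ exactly when the span of the $dg_i(x)$ contains the nonzero covector $d\varphi_a(x)$. This is a further condition of codimension $m$. If it holds, write $d\varphi_a(x)=\sum\gamma_i\,dg_i(x)$, where $\gamma\ne0$. The quadratic part of $\varphi_a|_X$ is the restriction to $T_xX$ of the quadratic part of $\varphi_a-\sum\gamma_ig_i$. When the $1$-jets of the $g_i$ are fixed, this is a surjective affine function of their $2$-jets. The squares form a subset of dimension $m$ in the space of quadratic forms on $T_xX$, which has dimension $\binom{m+1}2$.

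Now let $(a,x)$ vary in $\Aff^e\times V$, which has dimension $e+m+c$. The critical triples $(a,x,g)$ form a constructible set of dimension at most $\dim\Gamma^c+e$. Those whose quadratic part is a square form a constructible set of dimension at most $\dim\Gamma^c+e-\binom m2$. Projecting to $\Gamma^c$ gives both assertions.
\end{proof}

\section{An infinitesimal quotient of projective space}\label{sec:quotient}

\subsection{Setup}

\begin{setup}\label{setup}
Let $q>1$ be a power of $p$, and let $N>r\ge1$ and $s\ge0$ be integers. Choose linear forms $\ell_1,\dots,\ell_N$ on $k^r$, any $r$ of which are linearly independent. Give
\[
R=k[x_1,\dots,x_N,t_1,\dots,t_s]
\]
its standard grading. The group scheme $H=\alpha_q^r=\Spec k[\varepsilon_1,\dots,\varepsilon_r]/(\varepsilon_1^q,\dots,\varepsilon_r^q)$ acts on $R$ by
\[
x_j\longmapsto\frac{x_j}{1+\ell_j(\varepsilon)x_j},\qquad t_i\longmapsto t_i .
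\]
On the fraction field, this action reads $1/x_j\mapsto1/x_j+\ell_j(\varepsilon)$.
\end{setup}

The coaction is homogeneous if each $\varepsilon_i$ has degree $-1$, so $R^H$ is a graded subring of $R$. It contains all $q$-th powers. Hence $R^H$ is finitely generated, and
\[
\PP^{N+s-1}=\Proj R\longrightarrow P:=\Proj R^H
\]
is a finite homeomorphism.

Let $I\subset\{1,\dots,N\}$ have $r$ elements, and put $x_I=\prod_{i\in I}x_i$. There is a unique $r$-tuple $\zeta_I=(\zeta_{I,1},\dots,\zeta_{I,r})$ of linear forms in the $1/x_i$, $i\in I$, such that $\ell_i(\zeta_I)=1/x_i$ for all $i\in I$. The action sends $\zeta_I$ to $\zeta_I+\varepsilon$. The elements
\[
c_{I,j}=1/x_j-\ell_j(\zeta_I),\qquad j\notin I,
\]
form a basis of the space of invariant linear forms in $1/x_1,\dots,1/x_N$. The element $u_{I,j}=(x_Ix_j)^qc_{I,j}$ is a homogeneous invariant polynomial, and it is divisible by $x_Ix_j$. Let $B\subset P$ be the common zero locus of all the $u_{I,j}$, and put $U=P\setminus B$.

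\begin{lemma}\label{lem:B}
We have $\dim B\le r+s-1$.
\end{lemma}

\begin{proof}
Stratify the common zero locus of the $u_{I,j}$ in $\Spec R$ by the support $\Sigma=\{j:x_j\ne0\}$. A stratum with $|\Sigma|\le r$ has dimension at most $r+s$. If $|\Sigma|>r$, choose $I\subset\Sigma$. Then $c_{I,j}$ vanishes on the stratum for each $j\in\Sigma\setminus I$. So $x_j$ is determined by $(x_i)_{i\in I}$, and the same bound holds.
\end{proof}

\subsection{Local coordinates}\label{sec:charts}
Let $\xi\in U$ be a closed point, and let $\Sigma=\{j:x_j(\xi)\neq0\}$. Choose $I$ and $j_0$ with $u_{I,j_0}(\xi)\ne0$. Then $I\cup\{j_0\}\subset\Sigma$. We drop the subscript $I$ from $\zeta$ and $c$, and we put $\lambda=1/c_{j_0}$. This is an invariant of degree $1$. Consider the following invariants of degree $0$:
\[
z_i=(\lambda\zeta_i)^q\quad(1\le i\le r),\qquad
\bar t_i=t_i/\lambda\quad(1\le i\le s),\qquad
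b_j=\begin{cases}\lambda c_j&j\in\Sigma\setminus I,\\ 1/(\lambda c_j)&j\notin\Sigma.\end{cases}
\]
Note that $b_{j_0}=1$. We write $b$ for the family of the remaining $b_j$. The homogeneous polynomial
\[
g=u_{I,j_0}\prod_{j\in\Sigma}x_j\prod_{j\notin\Sigma}(x_Ix_jc_j)
\]
does not vanish at $\xi$. We call $U_\xi=D_+(g^q)\subset U$ a \emph{standard chart} at $\xi$.

\begin{proposition}\label{prop:charts}
The functions $(z,b,\bar t)$ identify $U_\xi$ with an open subset of $\Aff^{N+s-1}$, and
\[
R^H[1/g^q]=\cO(U_\xi)[\lambda^{\pm1}].
\]
The coordinate ring of the preimage of $U_\xi$ in $\Proj R$ is a free $\cO(U_\xi)$-module, with basis the monomials in the $\lambda\zeta_i$ having all exponents less than $q$.

In particular, $U$ is smooth, the sheaf $L=\cO_P(1)|_U$ is invertible with local generator $\lambda$, and $\cO_P(m)|_U=L^m$ for all $m$.
\end{proposition}

\begin{proof}
Put $y=\lambda\zeta$. We have
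\begin{equation}\label{eq:x}
\begin{aligned}
\lambda/x_i&=\ell_i(y)&&(i\in I),\\
\lambda/x_j&=b_j+\ell_j(y)&&(j\in\Sigma\setminus I),\\
1/(x_jc_j)&=1+b_j\ell_j(y),\qquad x_j=\lambda b_j\cdot(x_jc_j)&&(j\notin\Sigma).
\end{aligned}
\end{equation}
Let $h\in k[y,b]$ be the product of the polynomials $\ell_i(y)$, $b_j+\ell_j(y)$ and $1+b_j\ell_j(y)$ that occur here. Then \eqref{eq:x} shows that
\[
R[1/g]=k[\lambda^{\pm1},y,b,\bar t\,][1/h^q].
\]
There are $N+s$ elements $\lambda,y,b,\bar t$, so they are algebraically independent. The group $H$ fixes $\lambda$, $b$, $\bar t$ and $h^q$, and it acts on $y$ by $y\mapsto y+\lambda\varepsilon$. Taking invariants gives
\[
R^H[1/g^q]=k[\lambda^{\pm1},z,b,\bar t\,][1/h^q],\qquad z_i=y_i^q .
\]
All the assertions follow by taking homogeneous parts.
\end{proof}

\subsection{The canonical class and jets}

\begin{lemma}\label{lem:canonical}
The $q$-th tensor power of $\omega_U\otimes L^{N+s-r(q-1)}$ is trivial.
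\end{lemma}

\begin{proof}
On $\Spec R^H$, consider the rational top form
\[
\eta=\bigwedge_{i=1}^rd(\zeta_{I,i}^q)\wedge\bigwedge_{j\notin I}dc_{I,j}\wedge\bigwedge_{i=1}^sdt_i .
\]
It is independent of $I$ up to a nonzero scalar. Indeed, $\zeta_{I,i}-\zeta_{I',i}$ is invariant, so its $q$-th power has zero differential on $\Spec R^H$. Moreover, $(c_{I,j})_j$ and $(c_{I',j})_j$ are bases of the same $k$-vector space.

Put $a=s-rq-(N-r)$. On a standard chart we have $\zeta_i^q=\lambda^{-q}z_i$, $c_j=\lambda^{-1}b_j^{\pm1}$ and $t_i=\lambda\bar t_i$. Up to a scalar, it follows that
\[
\eta=\lambda^a\prod_{j\notin\Sigma}b_j^{-2}\cdot\frac{d\lambda}\lambda\wedge dz\wedge db\wedge d\bar t .
\]
Thus $\eta$ defines a rational section of $\omega_U\otimes L^a$ whose divisor on this chart is $-2\sum_{j\notin\Sigma}\divi(b_j)$. By \eqref{eq:x}, the section $\prod_jx_j^{2q}$ of $L^{2qN}$ has divisor $2q\sum_{j\notin\Sigma}\divi(b_j)$ there. Hence $(\omega_U\otimes L^{a+2N})^q$ is trivial, and $a+2N=N+s-r(q-1)$.
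\end{proof}

Put $d=q(r+1)$. It is essential that $d$ does not depend on $N$.

\begin{lemma}\label{lem:jets}
The space $R^H_d$ has no base point on $P$ and generates $1$-jets of $L^d$ on $U$. The space $R^H_{2d}$ generates $2$-jets of $L^{2d}$ on $U$.
\end{lemma}

\begin{proof}
The invariants $x_j^d$ and $t_i^d$ have no common zero. Take a standard chart at $\xi\in U$. The element $\sigma=(x_Ix_{j_0})^q$ lies in $R^H_d$ and does not vanish at $\xi$. Each of the following functions becomes an element of $R^H_d$ when multiplied by $\sigma$:
\begin{align*}
x_j^qc_{j_0}^q&=(x_j/\lambda)^q&&(j\in\Sigma),\\
x_j^qc_{j_0}^{q-1}c_j&=(x_j/\lambda)^q\,b_j&&(j\in\Sigma\setminus I),\\
x_j^qc_j^{q-1}c_{j_0}&=(x_jc_j)^q\,b_j&&(j\notin\Sigma),\\
t_ic_{j_0}&=\bar t_i&&(1\le i\le s).
\end{align*}
We show that their differentials span the cotangent space at $\xi$.

By \eqref{eq:x}, the inverses of the units $(x_i/\lambda)^q$, $i\in I$, are independent linear forms in $z$. So the span contains every $dz_i$. For $j\in\Sigma\setminus I$, the first two lines show that it contains $db_j$. For $j\notin\Sigma$, we have $b_j(\xi)=0$ and $(x_jc_j)^q(\xi)=1$, so the third line gives $db_j$. The last line gives $d\bar t_i$.

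This proves the assertion on $1$-jets. Products of two elements of $R^H_d$ then generate $2$-jets.
\end{proof}

\subsection{Complete intersections}

\begin{proposition}\label{prop:ci}
Let $e\in\{1,2\}$ and $c\ge r+s$, and assume that $n:=N+s-1-c\ge3$. Let $X\subset P$ be cut out by $c$ general elements of $R^H_{ed}$. Then $X$ is contained in $U$, and it is a smooth projective variety of dimension $n$ and Picard number one. The line bundle $L|_X$ is ample, and
\[
-K_X\equiv\bigl(N+s-r(q-1)-ced\bigr)L|_X .
\]
\end{proposition}

\begin{proof}
The linear system has no base point on $P$, and $c>\dim B$ by Lemma~\ref{lem:B}. So $X$ misses $B$. By Lemmas~\ref{lem:jets} and~\ref{lem:bertini}(i), it is smooth of dimension $n$.

The same equations define a complete intersection $Z\subset\PP^{N+s-1}$. The map $Z\to X$ is a finite homeomorphism, and it pulls $L$ back to $\cO_Z(1)$. Hence $X$ is connected and $L|_X$ is ample. The Picard group of any complete intersection of dimension at least $3$ in projective space is generated by $\cO(1)$ \cite[Exp.~XII, Cor.~3.7]{SGA2}. Pullback along a finite surjection is injective on numerical classes of divisors, so $X$ has Picard number one. The formula for $K_X$ follows from Lemma~\ref{lem:canonical} and adjunction.
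\end{proof}

From now on we also write $L$ for $L|_X$. We cover $U$ by finitely many standard charts $U_\alpha$ and put $X_\alpha=X\cap U_\alpha$. When several charts are in play, the functions of \S\ref{sec:charts} carry a subscript $\alpha$.

\section{Fano varieties of large index}\label{sec:index}

\begin{proof}[Proof of Theorem~\ref{thm:A}(i)]
Take $q=p$, $r=1$, $s=0$ and $N=n+2$ in Setup~\ref{setup}, so that $d=2p$. Apply Proposition~\ref{prop:ci} with $c=e=1$. We obtain a smooth variety $X$ of dimension $n$ and Picard number one, with $-K_X\equiv(n+3-3p)L$. It is Fano because $n\ge3p-2$.

The differences $\zeta_\alpha-\zeta_\beta$ are invariants of degree $-1$, so they form a \v Cech cocycle with values in $L^{-1}$. Suppose that $\zeta_\alpha-\zeta_\beta=h_\alpha-h_\beta$ with $h_\alpha\in H^0(X_\alpha,L^{-1})$. Let $Z\subset\PP^{n+1}$ be the hypersurface lying over $X$. The elements $\zeta_\alpha-h_\alpha$ glue to a global section of $\cO_Z(-1)$, and this section must be zero. Then $\lambda_\alpha\zeta_\alpha$ lies in $\cO(X_\alpha)$. This is impossible, since $1$ and $\lambda_\alpha\zeta_\alpha$ belong to a basis over $\cO(X_\alpha)$ by Proposition~\ref{prop:charts}. Therefore $H^1(X,L^{-1})\ne0$.
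\end{proof}

For the second part we use the following theorem of \cite{JLR25}. Let $V$ be a projective variety of dimension $n$, let $M$ be a nef line bundle on $V$, and let $C$ be an irreducible curve in the smooth locus of $V$ with $K_V\cdot C<0$. Then $V$ contains a rational curve $C'$ such that
\begin{equation}\label{eq:bb}
M\cdot C'\le(n+1)\,\frac{M\cdot C}{-K_V\cdot C}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:A}(ii)]
Write $-K_X\equiv\iota L$ and $n=\dim X$, and suppose that $H^1(X,L^{-1})\ne0$. We have $H^1(X,L^{-m})=0$ for $m\gg0$. So for some $m\ge1$ there is a nonzero class in $H^1(X,L^{-m})$ that is killed by Frobenius. Represent it by a cocycle $(g_{\alpha\beta})$ on an affine cover, and write $g_{\alpha\beta}^p=f_\alpha-f_\beta$.

The equations $w_\alpha^p=f_\alpha$ define a divisor $V_0$ in the $L^{-m}$-torsor given by the cocycle. No $f_\alpha$ is a $p$-th power, because $X$ is normal and the class is nonzero. So $V_0$ is integral. By adjunction, its dualizing sheaf is the pullback of $\omega_X\otimes L^{-(p-1)m}$.

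Let $V$ be the normalization of $V_0$, and let $M$ be the pullback of $L$ to $V$. A general complete intersection curve $C\subset V$ lies in the smooth locus and meets the conductor properly. Hence $-K_V\cdot C\ge(\iota+p-1)\,M\cdot C$. Since $M$ is ample, \eqref{eq:bb} gives $1\le(n+1)/(\iota+p-1)$. That is, the coindex is at least $p-1$.
\end{proof}

\section{Torsors with terminal singularities}\label{sec:terminal}

\subsection{The torsor}\label{sec:torsor}
Fix $q,r,n$ as in Theorem~\ref{thm:B}. In Setup~\ref{setup} take $s=r$ and $N=n+r+1$. Let $X$ be as in Proposition~\ref{prop:ci}, with $c=2r$ and $e=2$. Then $X$ has dimension $n$, and
\[
-K_X\equiv\bigl(n+1+3r-rq(4r+5)\bigr)L .
\]
So $X$ is a smooth Fano variety of Picard number one.

The expressions
\[
g_{\alpha\beta}=\sum_{i=1}^rt_i(\zeta_{\alpha,i}-\zeta_{\beta,i}),\qquad
f_\alpha=\sum_{i=1}^rt_i^q\zeta_{\alpha,i}^q=\sum_{i=1}^r\bar t_{\alpha,i}^{\,q}\,z_{\alpha,i}
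\]
are invariants of degree $0$. They are therefore regular functions on $U_\alpha\cap U_\beta$ and on $U_\alpha$, respectively. The $g_{\alpha\beta}$ form an additive cocycle, and $g_{\alpha\beta}^q=f_\alpha-f_\beta$.

Let $T\to X$ be the $\Aff^1$-bundle obtained by gluing the schemes $X_\alpha\times\Spec k[w_\alpha]$ along $w_\alpha=w_\beta+g_{\alpha\beta}$. The functions $w_\alpha^q-f_\alpha$ glue to a function $\theta\colon T\to\Aff^1$. We put
\[
Y=\theta^{-1}(0).
\]
Translation of the $w_\alpha$ makes $\pi\colon Y\to X$ a torsor under $\alpha_q$.

\begin{theorem}\label{thm:terminal}
If the equations of $X$ are general, then $Y$ is a Gorenstein terminal Fano variety of Picard number one. It has hypersurface singularities, and its singular locus has codimension $r$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:terminal}}
Let $S_U\subset U$ be the zero scheme of the sections $t_1,\dots,t_r$ of $L$, and put $S=S_U\cap X$. By Proposition~\ref{prop:charts}, $S_U$ is smooth of codimension $r$ in $U$. On each chart, $z_1,\dots,z_r$ are part of a system of coordinates on $S_U$. We omit $\alpha$ when working in a single chart.
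\smallskip

\emph{Step 1: genericity.}
By Lemma~\ref{lem:jets}, the space $R^H_{2d}$ generates $2$-jets on $U$, and hence on $S_U$. The scheme $S$ is nonempty because $L$ is ample and $n\ge r$. By Lemma~\ref{lem:bertini}(i), it is smooth of dimension $n-r$. So $\bar t_1,\dots,\bar t_r$ are part of a regular system of parameters of $X$ at each point of $S$.

The form $df=\sum\bar t_i^{\,q}\,dz_i$ has no zero on $U_\alpha\setminus S_U$. Lemma~\ref{lem:bertini}(ii), applied with $e=0$, gives the following.
\begin{itemize}
\item[(a)] The function $f|_X$ has finitely many critical points on $X_\alpha\setminus S$. At each of them its quadratic part is not a square.
\end{itemize}
For $a=(a_2,\dots,a_r)\in k^{r-1}$, the function $\varphi_a=z_1+\sum_{i\ge2}a_i^qz_i$ has no critical point on $S_U\cap U_\alpha$. Since $r-1<\binom{n-r}2$, the same lemma gives a second statement.
\begin{itemize}
\item[(b)] The pairs $(a,x)$ such that $x$ is a critical point of $\varphi_a|_S$ form a set of dimension at most $r-1$. For each such pair, the quadratic part of $\varphi_a|_S$ at $x$ is not a square.
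\end{itemize}
We may assume that (a) and (b) hold in every chart, and that (b) also holds with any other index in place of $1$.
\smallskip

\emph{Step 2: $Y$ is a normal Fano variety.}
The scheme $Y$ is a Cartier divisor in the smooth variety $T$, so it is Gorenstein. Its local equation is $w^q-f$. It is therefore singular exactly over the critical points of $f|_X$, that is, over $S$ and over the finite set in (a). This locus has codimension $r\ge2$, so $Y$ is normal by Serre's criterion.

The map $\pi$ is a finite universal homeomorphism. Hence $Y$ is integral and projective, of Picard number one. The forms $dw_\alpha$ trivialize $\omega_{T/X}$, and $Y$ is a principal divisor in $T$. So $\omega_Y=\pi^*\omega_X$, and $-K_Y$ is ample.
\smallskip

\emph{Step 3: valuations not centred over $S$.}
Let $v$ be an exceptional divisorial valuation whose centre is not contained in $\pi^{-1}(S)$. If the centre meets the smooth locus, then $a_Y(v)\ge2$. Otherwise the centre is a closed point over one of the critical points $x$ in (a). There $Y$ has equation
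\[
\bigl(f-f(x)\bigr)-\bigl(w-f(x)^{1/q}\bigr)^q=0 .
\]
By (a), we can choose local parameters of $X$ at $x$ so that the restriction of $f-f(x)$ to the plane of the first two parameters begins with $x_1x_2$. Lemma~\ref{lem:node} gives $a_Y(v)\ge2$.
\smallskip

\emph{Step 4: a blow-up.}
The functions $g_{\alpha\beta}$ lie in the ideal of $S$. Hence the equations $\bar t_1=\dots=\bar t_r=w=0$ define a smooth closed subscheme $C\subset T$ of codimension $r+1$, whose support is $\pi^{-1}(S)$. The divisor $Y$ has equation
\[
w^q=\sum_{i=1}^r\bar t_i^{\,q}z_i ,
\]
so it has multiplicity $q$ along $C$. Blow up $C$ in $T$, and let $\mu\colon\widetilde Y\to Y$ be the strict transform. Let $E$ be the restriction of the exceptional divisor to $\widetilde Y$. It is an effective Cartier divisor with support $\mu^{-1}(C)$. Adjunction gives
\begin{equation}\label{eq:discrepancy}
\omega_{\widetilde Y}=\mu^*\omega_Y\bigl((r-q)E\bigr).
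\end{equation}

We claim that $\widetilde Y$ is normal and log canonical. In the chart of the blow-up where $w$ generates the exceptional ideal, $\widetilde Y$ has equation $1=\sum(\bar t_i/w)^qz_i$. At each of its points some $\bar t_i/w$ is a unit. So $\widetilde Y$ is covered by the charts where one of the $\bar t_i$ generates the exceptional ideal, and by symmetry we may take $i=1$. Write $w=\bar t_1\tilde w$ and $\bar t_i=\bar t_1v_i$ for $i\ge2$. Then $\widetilde Y$ has equation
\[
\tilde w^q=\tilde f,\qquad\tilde f=z_1+\sum_{i\ge2}v_i^qz_i .
\]

A closed point $y$ of $E$ in this chart is determined by its image $x\in S$ and by $a=(v_i(y))_{i\ge2}$. Choose functions $x_1,\dots,x_{n-r}$ on $X$ that restrict to local parameters of $S$ at $x$. Together with
\[
\bar t_1,\qquad v_i-a_i\quad(i\ge2),\qquad\tilde w-\tilde w(y),
\]
they form local parameters at $y$ on the blow-up of $T$. The common zero locus of the displayed functions is a copy of the germ $(S,x)$. On it, $\tilde f-\tilde w^q$ restricts to $\varphi_a|_S-\varphi_a(x)$.

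If $x$ is not a critical point of $\varphi_a|_S$, then $\widetilde Y$ is smooth at $y$. By (a) and (b), the singular locus of $\widetilde Y$ thus has dimension at most $r-1\le n-2$. Since $\widetilde Y$ is a hypersurface in a smooth variety, it is normal. If $x$ is a critical point, then by (b) the parameters $x_j$ can be chosen so that Lemma~\ref{lem:node} applies at $y$. Away from $E$, the map $\mu$ is an isomorphism and Step 3 applies. This proves the claim.
\smallskip

\emph{Step 5: conclusion.}
Let $v$ be a divisorial valuation whose centre on $Y$ is contained in $\pi^{-1}(S)$. Its centre on $\widetilde Y$ lies in $E$, so $v(E)\ge1$. By \eqref{eq:discrepancy} and Step 4,
\[
a_Y(v)=a_{\widetilde Y}(v)+(r-q)\,v(E)\ \ge\ r-q\ \ge\ 2 .
\]
Together with Step 3, this shows that $Y$ is terminal.\qed

\section{Fibrations without sections}\label{sec:fibration}

We keep the notation of \S\ref{sec:torsor} and take $X$ general.

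\begin{proof}[Proof of Theorem~\ref{thm:C}]
Add a section $X_\infty$ at infinity to $T\to X$. This gives a $\PP^1$-bundle $\rho\colon\cY\to X$, and $\cY$ is a smooth projective variety of dimension $n+1$ and Picard number two. The function $\theta=w_\alpha^q-f_\alpha$ is monic of degree $q$ in $w_\alpha$. It therefore extends to a morphism $\theta\colon\cY\to\PP^1$ such that
\[
\theta^*(\infty)=qX_\infty ,
\]
and $(\rho,\theta)\colon\cY\to X\times\PP^1$ is finite.

The relative form $dw_\alpha$ has divisor $-2X_\infty$. Hence
\[
-K_{\cY}\equiv\rho^*(-K_X)+\tfrac2q\,\theta^*(\infty).
\]
This is the pullback of an ample class under a finite morphism, so $\cY$ is Fano.

For $a\in k$, the substitution $w_\alpha\mapsto w_\alpha+a^{1/q}$ identifies $\theta^{-1}(a)$ with $Y$. By Theorem~\ref{thm:terminal}, this proves (i). These fibres are integral, so $\theta_*\cO_{\cY}=\cO_{\PP^1}$. As $\cY$ is Fano of Picard number two, $\theta$ is a Mori fibre space. Finally, $X_\infty\cong X$ is a smooth Fano variety, which proves (ii). A section of $\theta$ would have intersection number $1$ with $qX_\infty$, which is impossible.
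\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $K=k((\tau))$, let $A=k[[\tau]]$. If $K$ is the function field of a curve, let $A$ be the local ring at a smooth closed point and let $\tau$ be a uniformizer. In both cases $A$ is an excellent discrete valuation ring with fraction field $K$, and $K$ is separable over $k(\tau)$.

Let $Y_K$ be the fibre of $\theta$ over the point $\tau^{-1}\in\Aff^1(K)$. Its local equations are
\begin{equation}\label{eq:twist}
w_\alpha^q=f_\alpha+\tau^{-1}.
\end{equation}
It is obtained from the generic fibre of $\theta$ by a separable field extension, so it is regular. Over $\bar K$, translation by $\tau^{-1/q}$ identifies it with $Y\times_k\bar K$. The conditions in Step 1 of \S\ref{sec:terminal} persist after extension of the algebraically closed ground field. So Theorem~\ref{thm:terminal} applies to $Y\times_k\bar K$, which proves (i).

For (ii), let $K'/K$ be a finite extension and let $y\in Y_K(K')$. Let $A'$ be a valuation ring of $K'$ dominating $A$, and let $e'$ be its ramification index. Since $X$ is proper, the image of $y$ in $X(K')$ extends to a morphism $\Spec A'\to X$. This morphism factors through some $X_\alpha$, so $f_\alpha(y)\in A'$. The right-hand side of \eqref{eq:twist} then has valuation $-e'$ at $y$, while the left-hand side is a $q$-th power. Hence $q$ divides $e'$.

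The ring $A$ is excellent and its residue field is algebraically closed. So $[K':K]$ is the sum of the indices $e'$ over all choices of $A'$, and $q$ divides $[K':K]$. Conversely, the fibre of $Y_K\to X\times_kK$ over a $k$-point of $X$ is a finite $K$-scheme of degree $q$. The greatest common divisor of the degrees of the closed points is therefore exactly $q$.
\end{proof}

\begin{remark}\label{rmk:smooth}
The variety $Y_K$ fails to be smooth exactly over the zeros of the global one-form $df_\alpha$ on $X$. This form vanishes on the common zero locus $S$ of $r\le n$ sections of an ample line bundle, and that locus is never empty. So the construction does not yield a smooth Fano variety without rational points. It would do so if one had a smooth Fano variety carrying an $\alpha_p$-torsor with smooth total space. We do not know whether such a variety exists.
\end{remark}

\begin{thebibliography}{GNT19}

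\bibitem[BT22]{BT22} F.~Bernasconi and H.~Tanaka, \emph{On del Pezzo type surfaces in positive characteristic}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[dJS03]{dJS03} A.~J.~de Jong and J.~Starr, \emph{Every rationally connected variety over the function field of a curve has a rational point}, Amer. J. Math. \textbf{125} (2003).

\bibitem[Esn03]{Esn03} H.~Esnault, \emph{Varieties over a finite field with trivial Chow group of $0$-cycles have a rational point}, Invent. Math. \textbf{151} (2003).

\bibitem[Fed83]{Fed83} R.~Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. \textbf{278} (1983).

\bibitem[Fuj90]{Fuj90} T.~Fujita, \emph{Classification theories of polarized varieties}, London Math. Soc. Lecture Note Ser. 155, Cambridge Univ. Press, 1990.

\bibitem[GHS03]{GHS03} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003).

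\bibitem[GNT19]{GNT19} Y.~Gongyo, Y.~Nakamura and H.~Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[Hir99]{Hir99} M.~Hirokado, \emph{A non-liftable Calabi--Yau threefold in characteristic $3$}, Tohoku Math. J. \textbf{51} (1999).

\bibitem[HL93]{HL93} W.~Haboush and N.~Lauritzen, \emph{Varieties of unseparated flags}, Contemp. Math. \textbf{153} (1993).

\bibitem[HM07]{HM07} C.~Hacon and J.~McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. \textbf{138} (2007).

\bibitem[HW02]{HW02} N.~Hara and K.-i.~Watanabe, \emph{$F$-regular and $F$-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002).

\bibitem[JLR25]{JLR25} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Optimal bounds in Bend-and-Break}, preprint (2025).

\bibitem[KO73]{KO73} S.~Kobayashi and T.~Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. \textbf{13} (1973).

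\bibitem[Kol95]{Kol95} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3) 32, Springer, 1996.

\bibitem[KU85]{KU85} T.~Katsura and K.~Ueno, \emph{On elliptic surfaces in characteristic $p$}, Math. Ann. \textbf{272} (1985).

\bibitem[Mad16]{Mad16} Z.~Maddock, \emph{Regular del Pezzo surfaces with irregularity}, J. Algebraic Geom. \textbf{25} (2016).

\bibitem[Muk89]{Muk89} S.~Mukai, \emph{Biregular classification of Fano $3$-folds and Fano manifolds of coindex $3$}, Proc. Nat. Acad. Sci. U.S.A. \textbf{86} (1989).

\bibitem[Sch07]{Sch07} S.~Schr\"oer, \emph{Weak del Pezzo surfaces with irregularity}, Tohoku Math. J. \textbf{59} (2007).

\bibitem[Ser58]{Ser58} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958.

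\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Tot19]{Tot19} B.~Totaro, \emph{The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay}, J. Algebraic Geom. \textbf{28} (2019), 751--771.

\bibitem[WW26]{WW26} J.~Waldron and J.~Witaszek, \emph{An irregular smooth Fano fourfold in positive characteristic}, arXiv:2609.29924 (2026).

\bibitem[Zha06]{Zha06} Q.~Zhang, \emph{Rational connectedness of log $\mathbf Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006).

\end{thebibliography}

\end{document}
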